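\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\oP}{\overline{\mathbf{P}}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\oW}{\overline{\mathbb{W}}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\oEnt}{\overline{\mathrm{Ent}}}
\newcommand{\Conf}{\mathrm{Config}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
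\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wh}{\widehat}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\dist}{dist}

\title{Large Deviations Principles at the microscopic scale for a general interacting gas beyond high temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Large Deviations Principle (LDP) for the tagged empirical field of a gas with a general positive definite interaction of finite order, in every regime with $N\beta\to\infty$. The interactions include the Riesz kernels $|x|^{-s}$, $0<s<d$, the logarithm in every dimension, and, for $d\geq 2$, bounded kernels of any finite smoothness. The rate function involves a renormalized energy which is an explicit integral of the structure factor. For all Riesz and logarithmic gases we also prove an LDP for the local point process, on windows whose size diverges arbitrarily slowly. The main tool is a screening procedure which cancels multipoles of any order and uses no equation for the kernel.
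\end{abstract}

\section{Introduction and motivation}

Given a pair interaction $g$ and a confining potential $V$ on $\R^d$, we study the Gibbs measure
\begin{equation}\label{Gibbs}
\mathrm d\bP_{N,\beta}=\frac{1}{Z_{N,\beta}}e^{-\beta\mathcal H_N(X_N)}\dd X_N,\qquad
\mathcal H_N(X_N)=\sum_{i\neq j}g(x_i-x_j)+N\sum_{i=1}^NV(x_i),
\end{equation}
where $X_N=(x_1,\dots,x_N)$ and $\beta=\beta(N)$. The best known examples are
\begin{equation}\label{Riesz}
g(x)=|x|^{-s}\quad(0<s<d),\qquad g(x)=-\log|x|\quad(s=0).
\end{equation}
Throughout, $n=N^{1/d}$. The microscopic state near a point $x_0$ is the local point process $\sum_i\delta_{n(x_i-x_0)}$. Its average over $x_0$, with $x_0$ kept as a label, is the tagged empirical field.

Two kinds of LDP are known for this field. Padilla-Garza \cite{PG} treats a general $g$ at high temperature, that is, for $N\beta$ constant. There the interaction only acts on the macroscopic density. Lebl\'e and Serfaty \cite{LS} treat the low temperature $\beta\sim N^{-s/d}$, at which the interaction shapes the point process, but only for \eqref{Riesz} with $s\geq d-2$. Their method needs $g$ to be the fundamental solution of a second order elliptic operator, possibly in one more dimension. This leaves three questions.
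\begin{itemize}
\item[1.] What is the renormalized energy of a general interaction? It is pointed out in \cite{PG} that even a definition is missing.
\item[2.] Is there an LDP at low temperature for a general interaction, or at least for the sub-Coulomb kernels $s<d-2$?
\item[3.] Can one describe rare events of the local point process at a given $x_0$, with no macroscopic average? This is the goal that motivates \cite{PG}.
\end{itemize}
We answer the first two questions for kernels whose Fourier transform decays like any power, up to a slowly varying factor. We answer the third one for all the kernels \eqref{Riesz}, for the statistics of the local point process in large windows.

\section{Setting and main definitions}

We write $\wh f(k)=\int e^{-2\pi ik\cdot x}f(x)\dd x$, and $\gamma_t$ is the Gaussian with $\wh{\gamma_t}(k)=e^{-t|k|^2}$. Functions are identified with measures. The cube of side $R$ centered at $0$ is $\square_R$, and $tQ$ is the concentric dilate of a cube $Q$.

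\begin{definition}\label{def:g}
We call $g$ an \emph{interaction of order $\alpha>0$} if
\[
g(x)=\int_{(0,1]}\gamma_t(x)\dd\varsigma(t)+c_g-\int(1-\cos2\pi\xi\cdot x)\,q(\xi)\dd\xi ,
\]
where $\varsigma$ is a finite positive measure, $c_g\in\R$, $q$ is even and continuous away from $0$, $\int\min(1,|\xi|^2)|q|<\infty$, and the symbol $\wh g:=\int\wh{\gamma_t}\dd\varsigma+q$ satisfies:
\begin{itemize}
\item[1.] Positivity. $\inf_{0<|\xi|\leq R}\wh g(\xi)>0$ for every $R$.
\item[2.] Regular variation. $\wh g(\xi)\sim a(|\xi|)$ at infinity, where $a$ is measurable and $a(\lambda t)/a(t)\to\lambda^{-2\alpha}$ as $t\to\infty$, for every $\lambda>0$.
\item[3.] If $\alpha>d/2$, then $\varsigma=0$. If $\alpha\leq d/2$, then $q(\xi)=O(|\xi|^{-d-c})$ at infinity for some $c>0$.
\end{itemize}
\end{definition}

For $\alpha>d/2$ the kernel is continuous and only items 1 and 2 are restrictions. For $\alpha\leq d/2$ we ask that the singularity be a mixture of Gaussians. Examples are \eqref{Riesz} and $-|x|^{-s}$ for $-2<s<0$, all with $2\alpha=d-s$, and the Yukawa and Mat\'ern kernels $\wh g=(1+4\pi^2|\xi|^2)^{-\alpha}$ for every $\alpha>0$.

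\begin{definition}\label{def:V}
A measurable $V:\R^d\to(-\infty,\infty]$ is \emph{regular} if there are a bounded open set $\Sigma$ and a bounded probability density $\mu$, continuous and positive on $\Sigma$ and zero elsewhere, such that:
\begin{itemize}
\item[1.] For some constant $c_V$, the function $\zeta=2g*\mu+V-c_V$ is nonnegative and vanishes on $\Sigma$.
\item[2.] $\int e^{-t_0\zeta}<\infty$ for some $t_0>0$.
\item[3.] If $\alpha>d/2$, then $d\geq2$, $\Sigma$ is a connected Lipschitz domain, and $\inf_\Sigma\mu>0$.
\end{itemize}
\end{definition}

Item 1 is the Euler--Lagrange equation for $\mathcal E_V(\mu)=\mathcal E(\mu)+\int V\dd\mu$, where $\mathcal E(\mu)=\iint g(x-y)\dd\mu\dd\mu$. So $\mu$ is the equilibrium measure.

\begin{definition}
Let $\Conf$ be the Polish space of locally finite point configurations in $\R^d$, with multiplicities and with the vague topology. Let $\mathsf t_y\cC$ be $\cC$ translated by $-y$. We identify $X_N$ with its blow-up $X=\sum_i\delta_{nx_i}$. The \emph{tagged empirical field} and the \emph{empirical field of a window} are
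\[
\oP_N(X)=\frac1{|\Sigma|}\int_\Sigma\delta_{(x,\mathsf t_{nx}X)}\dd x,\qquad
\mathbf L_R(\cC)=\frac1{R^d}\int_{\square_R}\delta_{\mathsf t_y\cC}\dd y .
\]
They belong to $\mathcal P(\Sigma\times\Conf)$ and $\mathcal P(\Conf)$, which carry the weak topology. A tagged process $\oP=|\Sigma|^{-1}\mathrm dx\otimes\oP^x$ is \emph{stationary} if a.e.\ $\oP^x$ is stationary. It is \emph{admissible} if, in addition, $\oP^x$ has intensity $\mu(x)$ for a.e.\ $x$.
\end{definition}

\begin{definition}
Let $\mathbf\Pi$ be the Poisson process of intensity $1$. For stationary processes we set
\[
\Ent[\bP]=\lim_{R\to\infty}R^{-d}\,\Ent\big[\bP|_{\square_R}\,\big|\,\mathbf\Pi|_{\square_R}\big],\qquad\oEnt[\oP]=\int_\Sigma\Ent[\oP^x]\dd x .
\]
By superadditivity of the relative entropy, the limit is a supremum (see \cite{GZ,LS}).
\end{definition}

Let $\bP$ be stationary with intensity $\rho$ and locally finite second moments. Its \emph{structure factor} is the positive, translation bounded measure $S$ such that $\mathrm{Var}\la\cC,\varphi\ra=\int|\wh\varphi|^2\dd S$ for Schwartz $\varphi$. If $\rho_2$ is the reduced second factorial moment measure, then for even Schwartz $\varphi$
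\begin{equation}\label{Srho}
\int\wh\varphi\,(\mathrm dS-\rho\dd k)=\int\varphi\,(\mathrm d\rho_2-\rho^2\dd x).
\end{equation}
Put $w(k)=|k|^{-2\alpha}$, with $w(0)=\infty$, and
\[
u_\tau=\frac1{\Gamma(\alpha)}\int_0^\tau\gamma_t\,t^{\alpha-1}\dd t,\qquad w_\tau=w-\wh{u_\tau}>0,\qquad c_\tau=\int(w_\tau-w\1_{|k|\leq1})\dd k .
\]

\begin{definition}
The \emph{renormalized energy} is
\[
\W(\bP)=\lim_{\tau\to0}\Big(\int w_\tau\dd S-\rho c_\tau\Big),
\]
and $\W(\bP)=\infty$ if second moments are infinite. We set $\oW(\oP)=\int_\Sigma\W(\oP^x)\dd x$ if $\oP$ is admissible, and $\oW(\oP)=\infty$ otherwise.
\end{definition}

By \eqref{Srho} and monotone convergence the limit exists in $(-\infty,\infty]$, and for every $\tau>0$
\begin{equation}\label{Wtau}
\W(\bP)=\int w_\tau\dd S-\rho c_\tau+\int u_\tau\dd\rho_2-\frac{\rho^2\tau^\alpha}{\Gamma(\alpha+1)} .
\end{equation}
If $\alpha>d/2$, this is simply $\int|k|^{-2\alpha}\dd S-\rho c_0$.

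\section{Main results}

The effective inverse temperature and the self-energy of a particle are
\[
\theta_N=N\beta\,a(n),\qquad e_N=c_g+\int(\wh g\,\1_{|\xi|\leq n}-q)\dd\xi .
\]
For \eqref{Riesz}, $\theta_N$ is a constant multiple of $\beta N^{s/d}$.

\begin{theorem}\label{thm:global}
Let $g$ be an interaction of order $\alpha>0$ and let $V$ be regular. Assume that $N\beta\to\infty$ and $\theta_N\to\theta\in[0,\infty]$. Let $\cJ(\oP)=\infty$ if $\oP$ is not admissible. Otherwise define $\cJ(\oP)$, and the speed $v_N$, by
\[
\begin{array}{lll}
\cJ=\oEnt+1-|\Sigma|,& v_N=N,&\text{if }\theta=0,\\
\cJ=\theta\oW+\oEnt+1-|\Sigma|,& v_N=N,&\text{if }0<\theta<\infty,\\
\cJ=\oW,& v_N=N\theta_N,&\text{if }\theta=\infty.
\end{array}
\]
Then $\min\cJ$ is finite, and the law of $\oP_N$ under $\bP_{N,\beta}$ satisfies an LDP at speed $v_N$ with good rate function $\cJ-\min\cJ$. Moreover
\[
\log Z_{N,\beta}=-\beta N^2\mathcal E_V(\mu)+\beta Ne_N-v_N\min\cJ+o(v_N).
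\]
\end{theorem}

\begin{theorem}\label{thm:local}
Let $d\geq1$, let $g$ be given by \eqref{Riesz} with $0\leq s<d$, let $V$ be regular, and assume that $\theta_N\to\theta\in(0,\infty)$. Fix $x_0\in\Sigma$ and put $\cC_N=\sum_i\delta_{n(x_i-x_0)}$. Let $\cJ_0(\bP)=\theta\W(\bP)+\Ent[\bP]$ if $\bP$ is stationary with intensity $\mu(x_0)$, and $\cJ_0(\bP)=\infty$ otherwise.
\begin{itemize}
\item[1.] There are $c,T_0>0$ such that, for $T\geq T_0$ and $R_0(T)\leq R\leq cn$,
\[
\bP_{N,\beta}\Big(\sum_{Q\subset\square_R}\cC_N(Q)^2>TR^d\Big)\leq e^{-cTR^d},
\]
where the sum runs over the unit lattice cubes. In particular the laws of $\cC_N$ are tight.
\item[2.] If $R_N\to\infty$ and $R_N=o(n)$, then $\mathbf L_{R_N}(\cC_N)$ satisfies an LDP at speed $R_N^d$ with good rate function $\cJ_0-\min\cJ_0$.
\item[3.] If $\cC$ is any subsequential limit in law of $\cC_N$, then $\mathbf L_R(\cC)$ satisfies the same LDP, at speed $R^d$, as $R\to\infty$.
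\end{itemize}
\end{theorem}

The proof of Theorem \ref{thm:global} also applies to ground states.

\begin{corollary}\label{cor}
Let $d\geq2$, $\alpha>d/2$, and let $g,\mu$ be as in Definitions \ref{def:g} and \ref{def:V}. Then
\[
\lim_{N\to\infty}\frac1{a(N^{1/d})}\inf_{X_N}\mathcal E\Big(\frac1N\sum_i\delta_{x_i}-\mu\Big)=C_{\alpha,d}\int_\Sigma\mu^{2-2\alpha/d},
\]
where $C_{\alpha,d}\in(0,\infty)$ is the minimum of $\int|k|^{-2\alpha}\dd S$ over stationary point processes of intensity $1$.
\end{corollary}

For the Mat\'ern kernel, the quantity minimized is the squared worst-case error of an equal-weight cubature rule on the unit ball of $H^\alpha(\R^d)$. So the optimal error has a sharp asymptotic constant for every smoothness $\alpha>d/2$.

\begin{remark}
We do not treat unbounded equilibrium densities, nor the case $d=1$, $\alpha>1/2$, in which the region filled in Lemma \ref{lem:fill} is disconnected. Theorem \ref{thm:local} is proved only for the kernels \eqref{Riesz}. We make no claim about uniqueness of the minimizers.
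\end{remark}

The proof has three parts.
\begin{itemize}
\item[1.] Screening (Proposition \ref{prop:screen}). A charge that is bounded below can be cut along the boundary of a cube at a controlled cost, provided that the background on the other side is slightly changed.
\item[2.] Discretization (Lemma \ref{lem:fill}). The changed background can be turned into particles at a small cost in energy and in entropy. For large $\alpha$ this requires constraints on multipoles at all scales.
\item[3.] For Theorem \ref{thm:local}, an inequality, \eqref{key}. It shows that replacing the particles in a cube by a suitable continuous density releases their local energy.
\end{itemize}

\section{Literature review}

At the macroscopic scale, LDPs for general interactions are proved in \cite{CGZ,GZe}. At the microscopic scale, general interactions have been studied when the limit is Poisson: see \cite{Lam,PPT} for convergence and \cite{PG} for the LDP. For the kernels of \cite{LS} and $\beta$ a power of $N$, the case $\theta=0$ of Theorem \ref{thm:global} is in the appendix of \cite{PG}.

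The closest work is \cite{LS}, which proves the case $0<\theta<\infty$ for \eqref{Riesz} with $s\geq d-2$. It relies on the electric renormalized energy and on the screening of \cite{SS,PS}. The short range case $s>d$ is in \cite{HLSS}. We keep from \cite{LS} the plan of sampling independent blocks and repairing them near their boundaries, but the repair is different. For $s<d-2$, a next order term is known for the related multimarginal transport problem \cite{CP}; see \cite{Lew} for a survey. Links between the electric energy and two-point statistics appear in \cite{L16,HL}. Truncating a kernel through a mixture of positive definite bumps is a known device, see \cite{CP,HRS}.

For Coulomb gases, local laws and local LDPs are due to Lebl\'e \cite{L17} and to Armstrong and Serfaty \cite{AS}, from whom we take the idea of a bootstrap on scales. Peilen and Serfaty \cite{PeS} prove local laws for $d-2<s<d$ and note that their tools would give the local LDP in that range. They leave $s<d-2$ aside. Theorem \ref{thm:local} covers the whole range $0\leq s<d$.

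For the order of magnitude in problems such as that of Corollary \ref{cor}, see \cite{BSSW,CFFM}. The use of a local limit theorem to produce equal-weight cubatures goes back to \cite{Pel}. Our screening is a stopping time variant of the Whitney decomposition.

\section{Preliminaries}

\subsection{Additional notation and definitions}

We fix an integer $A\geq\alpha+d+1$. Constants, including those in $\ls$, may depend on $d,g,V,A$. Distances to sets are taken in the sup norm. We let $\cD_j$, $j\geq0$, be the dyadic cubes of side $2^j$, and
\[
\D(\sigma)=\sum_{Q\in\cD_0}|\sigma|(Q)^2,\qquad\|\psi\|_*=\sum_{Q\in\cD_0}\sup_Q|\psi| .
\]
For a finite signed measure $\sigma$ and a function $m\geq0$,
\begin{equation}\label{D}
\int|\psi||\wh\sigma|^2\ls\|\psi\|_*\D(\sigma),\qquad\D(\sigma)\ls\int_{|k|\leq1}|\wh\sigma|^2+\int m^2\quad\text{if }\sigma\geq-m .
\end{equation}
The first bound follows from $\|\varphi*\sigma\|_2^2\ls\D(\sigma)$, for a Schwartz $\varphi$, applied to the modulations of $\sigma$. For the second, take a Schwartz $\varphi\geq\1_{\square_2}$ with $\wh\varphi$ supported in the unit ball, and use $\D(\sigma)\leq\|\varphi*|\sigma|\|_2^2$ and $|\sigma|\leq\sigma+2m$.

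Let $\Leb=\sum_j\mathrm dx^{\otimes j}/j!$ be the reference measure on finite configurations, and $h(\bQ)=\E_{\bQ}\log(\mathrm d\bQ/\mathrm d\Leb)$. For configurations in a set $U$ we have $h(\bQ)=\Ent[\bQ\,|\,\mathbf\Pi|_U]-|U|$. By Jensen's inequality,
\begin{equation}\label{Jensen}
\log\int_{\mathcal A}e^{-\Psi}\dd\Leb\geq-h(\bQ)-\E_{\bQ}\Psi\qquad\text{if }\bQ(\mathcal A)=1 .
\end{equation}
If $\bQ'$ is obtained from $\bQ$ by conditioning on an event of probability $p$, which may involve additional randomness, then
\begin{equation}\label{cond}
p\,\Ent[\bQ'\,|\,\mathbf\Pi|_U]\leq\Ent[\bQ\,|\,\mathbf\Pi|_U]+\log2 .
\end{equation}

\subsection{The splitting formula}

Put $w_N=\wh g(n\,\cdot)/a(n)$, $\varsigma_N((0,t])=\varsigma((0,t/n^2])/a(n)$, and
\[
u_{N,\tau}=\int_{(0,\tau]}\gamma_t\dd\varsigma_N\geq0,\qquad w_{N,\tau}=w_N-\wh{u_{N,\tau}},\qquad c_{N,\tau}=\int(w_{N,\tau}-w_N\1_{|k|\leq1}).
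\]
Here $\tau\in(0,1]$ if $\alpha\leq d/2$. \emph{If $\alpha>d/2$ we always take $\tau=0$, and limits $\tau\to0$ are void.}

\begin{lemma}\label{lem:symbol}
As $N\to\infty$, $w_N\to w$ locally uniformly away from $0$, and $w_N(k)\to\infty$ as $(N,k)\to(\infty,0)$. For large $N$ we have $w_N\geq c$ on the unit ball, $w_N(k)\ls|k|^{-2\alpha-1/4}$ for $1/n\leq|k|\leq1$, and $1/a(n)\ls n^{2\alpha+1/4}$. Moreover, for $\epsilon>0$,
\[
\|(w_{N,\tau}-w_\tau)\1_{|k|\geq\epsilon}\|_*\to0,\qquad c_{N,\tau}\to c_\tau,\qquad\int u_{N,\tau}=\varsigma_N((0,\tau])\to\frac{\tau^\alpha}{\Gamma(\alpha+1)}.
\]
\end{lemma}

\begin{proof}
The claims on $w_N$ follow from the uniform convergence theorem and Potter's bounds \cite[Theorems 1.5.2, 1.5.6]{BGT}, and from item 1 of Definition \ref{def:g} where $n|k|$ is bounded. If $\alpha>d/2$, Potter's bounds also give a summable majorant at infinity. If $\alpha\leq d/2$, then $|q(nk)|/a(n)\leq o(1)|k|^{-d-c}$ for $|k|\geq\epsilon$. So the Laplace transforms of $\varsigma_N$ converge, and $\varsigma_N\to t^{\alpha-1}\mathrm dt/\Gamma(\alpha)$ on bounded intervals by the continuity theorem. Finally $\int_{t>\tau}e^{-t|k|^2}\dd\varsigma_N\ls e^{-\tau|k|^2}$ for $|k|\geq1$.
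\end{proof}

Let $\cC$ be a finite configuration, $m$ a bounded function with compact support and $\int m=|\cC|$, and $\nu=\cC-m$. We define
\begin{equation}\label{F}
\F_N(\cC,m)=\int w_{N,\tau}|\wh\nu|^2-|\cC|\,c_{N,\tau}+\iint^{\neq}u_{N,\tau}(x-y)\dd\nu\dd\nu ,
\end{equation}
where $\neq$ omits the interaction of each particle with itself. By Plancherel's theorem this does not depend on $\tau$. Let $m_N=\mu(\cdot/n)$ and $\F_N(X)=\F_N(X,m_N)$. Expanding $\mathcal H_N$ around $N\mu$ and rescaling gives
\begin{equation}\label{split}
\beta\mathcal H_N(X_N)=\beta N^2\mathcal E_V(\mu)-\beta Ne_N+\theta_N\F_N(X)+N\beta\sum_i\zeta(x_i).
\end{equation}
For small $\tau$ we have $w_{N,\tau}\geq w_N/2$ on the unit ball. Outside it, the negative part of $w_{N,\tau}$ tends to $0$ in $\|\cdot\|_*$. The last term of \eqref{F} is at least $-2N\|m_N\|_\infty\int u_{N,\tau}$. With \eqref{D} we get, for large $N$ and $\nu=X-m_N$,
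\begin{equation}\label{coercive}
\F_N(X)\geq c\int_{|k|\leq1}w_N|\wh\nu|^2+c\,\D(\nu)-CN .
\end{equation}

Let $\|\sigma\|_N^2=\int(|k|+1/n)^{-2A}|\wh\sigma|^2$. If $\sigma$ has mass zero and is supported in $\square_{Cn}$, then
\begin{equation}\label{low}
\int_{|k|\leq\epsilon}w_N|\wh\sigma|^2\ls(\epsilon+1/n)\|\sigma\|_N^2\qquad(0<\epsilon\leq1).
\end{equation}
On $|k|\geq1/n$ this follows from Lemma \ref{lem:symbol}. For the rest, let $\tilde\sigma$ be the image of $\sigma$ under $x\mapsto x/n$. Testing against a cutoff times $e^{-2\pi i\xi\cdot x}-1$ gives $|\wh{\tilde\sigma}(\xi)|\ls|\xi|\,\|\tilde\sigma\|_{H^{-A}}$ for $|\xi|\leq1$. So $|k|\leq1/n$ contributes $\ls n^{-2A}a(n)^{-1}\|\sigma\|_N^2$.

\subsection{Atoms and discrepancies}

A compactly supported measure is \emph{balanced} if it annihilates the polynomials of degree $<A$. For a cube $Q$, let $\pi_Q\sigma$ be the function that vanishes outside $Q$, is a polynomial of degree $<A$ on $Q$, and makes $\sigma-\pi_Q\sigma$ balanced. Then $|Q|\,\|\pi_Q\sigma\|_\infty$ is comparable to the largest $|\la\sigma,P\ra|$, where $P$ runs over the monomials of degree $<A$ centered and scaled to $Q$.

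An \emph{atom} of level $j$ and size $t$ is a balanced measure supported in a cube of side $C2^j$. It must be a function bounded by $t$ if $j\geq1$, and have total variation at most $t$ if $j=0$. An \emph{atomic decomposition} writes a measure as a finite sum of atoms whose cubes have bounded overlap within each level.

A \emph{weight} is a radial nonincreasing function $\lambda$ on the unit ball whose values $\lambda_j$ at $|k|=2^{-j}$ satisfy $\lambda_0=1$ and $4^\alpha\leq\lambda_{j+1}/\lambda_j\leq2^{2A-1}$. The \emph{$\lambda$-cost} of a decomposition with levels $j_i$ and sizes $t_i$ is $\sum_i\lambda_{j_i}2^{j_id}t_i^2$. Constants below do not depend on $\lambda$.

\begin{lemma}\label{lem:atoms}
If $\sigma$ has an atomic decomposition, then $\int_{|k|\leq1}\lambda|\wh\sigma|^2$ is at most a constant times its $\lambda$-cost. If all the atoms have level $j$, then $\|\sigma\|_N^2\leq\int|k|^{-2A}|\wh\sigma|^2\ls2^{j(2A+d)}\sum_it_i^2$.
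\end{lemma}

\begin{proof}
Since $A>d/2$, on a cube $B$ of side $C2^j$ a function $\varphi$ is uniformly within $C2^{j(A-d/2)}\|\nabla^A\varphi\|_{L^2(B)}$ of a polynomial of degree $<A$. Cauchy--Schwarz and duality give the second claim.

Let $\sigma_j$ be the sum of the atoms of level $j$, and $T_j$ their cost. We use the second claim for $l\geq j$ and Plancherel's theorem for $l<j$. On the shell $2^{-l-1}<|k|\leq2^{-l}$ this gives
\[
\int\lambda|\wh{\sigma_j}|^2\ls\frac{\lambda_l}{\lambda_j}\min(1,4^{(j-l)A})\,T_j\leq2^{-c|l-j|}T_j .
\]
The triangle inequality on each shell and Young's inequality for sequences give the first claim.
\end{proof}

A \emph{bump} on $Q\in\cD_j$ is a smooth function supported in $3Q$ with $2^{j|\gamma|}|\partial^\gamma\varphi|\leq1$ for $|\gamma|\leq A$. The \emph{discrepancy} of $\nu$ is $\Delta_Q(\nu)=|Q|^{-1}\sup|\la\nu,\varphi\ra|$, the supremum being over bumps on $Q$.

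\begin{lemma}\label{lem:disc}
For a finite signed measure $\nu$,
\[
\sum_{j\geq0}\lambda_j\sum_{Q\in\cD_j}|Q|\Delta_Q(\nu)^2\ls\int_{|k|\leq1}\lambda|\wh\nu|^2+\D(\nu).
\]
For a stationary process of intensity $\rho$, and $Q_j\in\cD_j$,
\[
\sum_{j\geq0}\lambda_j\E\,\Delta_{Q_j}(\cC-\rho)^2\ls\int_{|k|\leq1}\lambda\dd S+\int_{|k|>1}|k|^{-2A}\dd S .
\]
\end{lemma}

\begin{proof}
Test $\nu$ against $\varphi=\sum_{Q\in\cD_j}\Delta_Q\varphi_Q$, where the $\varphi_Q$ are nearly optimal bumps. Since $\int(1+2^j|k|)^{2A}|\wh\varphi|^2\ls\sum|Q|\Delta_Q^2$, we obtain
\[
\sum_{Q\in\cD_j}|Q|\Delta_Q^2\ls\int(1+2^j|k|)^{-2A}|\wh\nu|^2 .
\]
Apply this to $\nu=\chi(\cC-\rho)$, where $\chi$ is a cutoff at scale $2^j$ equal to $1$ on $3Q_j$. We have $\E|\wh\nu|^2=|\wh\chi|^2*S$, so Peetre's inequality gives $\E\Delta_{Q_j}^2\ls\int(1+2^j|k|)^{-2A}\dd S$. Finally, $\sum_j\lambda_j(1+2^j|k|)^{-2A}$ is $\ls\lambda(k)$ for $|k|\leq1$ and $\ls|k|^{-2A}$ for $|k|>1$.
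\end{proof}

\section{Screening}

Multiplication by the indicator of a cube is unbounded on $H^{-\alpha}$ for $\alpha\geq1/2$. For charges that are bounded below, a uniformly small correction repairs this.

\begin{proposition}\label{prop:screen}
For every $\delta\in(0,1/4]$ there are $\epsilon_\delta,C_\delta>0$ with the following property. Let $U$ be a cube of side $L\geq8/\delta$, let $\Omega$ be $U$ or $U^c$, and let $\rho>0$. Let $\nu$ be a signed measure with $\nu\geq-\rho$ on $10U$ and with $\1_\Omega\nu$ supported in $3U$. Let $J$ be the largest integer with $2^J\leq\delta L/4$, and assume that
\begin{equation}\label{top}
\Delta_Q(\nu)\leq\epsilon_\delta\rho\quad\text{for all }Q\in\cD_{J-1}\cup\cD_J\text{ that meet }4U .
\end{equation}
Then there is a function $b$ with $|b|\leq\rho/10$, vanishing on $\Omega$ and at distance more than $\delta L/2$ from $\partial U$, such that $\1_\Omega\nu+b$ has an atomic decomposition with cubes in $CU$. For every weight $\lambda$, its cost is at most
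\begin{equation}\label{cost}
C\Big(\rho^2L^{d-1}+\D(\1_\Omega\nu)+\sum_{j\leq J}\lambda_j\mathsf E_j\Big)+C_\delta\lambda_J\mathsf E_J,\qquad\mathsf E_j:=\sum_{Q\in\cD_j,\ Q\cap4U\neq\emptyset}|Q|\Delta_Q(\nu)^2 .
\end{equation}
The constants $C$, and those of the decomposition, do not depend on $\delta$.
\end{proposition}

\begin{proof}
The charge near $\partial U$ is passed to larger and larger scales until its discrepancy is small. It is then cancelled on the other side.

\textbf{Step 1}[Stopping rule]

For each $j$ let $(\psi_Q)_{Q\in\cD_j}$ be a smooth partition of unity, obtained by translating and dilating one nonnegative function, with $\psi_Q$ supported in $2Q$. Call $Q\in\cD_j$ a \emph{boundary cube} if $\dist(Q,\partial U)\leq3\cdot2^j$. The sum of $\psi_Q$ over these cubes equals $1$ within $\frac52 2^j$ of $\partial U$, and vanishes beyond $\frac92 2^j$. A boundary cube is \emph{light} if $\Delta_Q\leq\epsilon_0\rho$ and \emph{heavy} otherwise, with $\epsilon_0$ to be chosen. Set
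\[
\vartheta_j=\sum_{Q\in\cD_j\text{ light}}\psi_Q,\qquad\chi_0=\1_\Omega,\qquad\chi_{j+1}=(1-\vartheta_j)\chi_j .
\]
Call $Q\in\cD_j$ \emph{rough} if $j=0$ and $Q$ is a boundary cube, or if $j\geq1$ and $3Q$ meets $2Q'$ for a heavy $Q'\in\cD_{j-1}$. Put $t_Q=\Delta_Q+\rho\1_{Q\text{ rough}}$. A heavy cube has $\rho\leq\Delta_{Q'}/\epsilon_0$, so summing over the cubes that meet $4U$,
\begin{equation}\label{tQ}
\sum_{Q\in\cD_j}|Q|t_Q^2\ls\mathsf E_j+\epsilon_0^{-2}\mathsf E_{j-1},\qquad\mathsf E_{-1}:=\rho^2L^{d-1}.
\end{equation}

\textbf{Step 2}[Two estimates]

Let $j\leq J$, and let $\varphi$ be a bump on $Q\in\cD_j$ supported in $2Q$. We claim that for every integer $p\geq1$
\begin{equation}\label{two}
|\la\nu,\chi_j\varphi\ra|\leq(C2^{-p}\rho+C_p\Delta_Q)|Q|,\qquad|\la\nu,\chi_j\varphi\ra|\ls t_Q|Q| .
\end{equation}
Let $\eta$ be a cutoff at scale $2^{j-p}$, equal to $1$ within $5\cdot2^{j-p}$ of $\partial U$ and to $0$ beyond twice that distance. The functions $\vartheta_i$ with $i\leq j-p$ vanish where $\eta\neq1$. So $(1-\eta)\chi_j\varphi$ is $C_p$ times a bump. Let $\tilde\psi\geq\1_{2Q}$ be a fixed multiple of a bump on $Q$. Since $|\nu|\leq\nu+2\rho$,
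\[
|\la\nu,\eta\chi_j\varphi\ra|\leq\la\nu+2\rho,\eta\tilde\psi\ra\leq(C_p\Delta_Q+C2^{-p}\rho)|Q| .
\]
This proves the first estimate, and also the second one when $Q$ is rough.

Suppose that $Q$ is not rough. If $j=0$, then $\chi_0$ is constant on $2Q$. If $j\geq1$, then on $3Q$ we have $\vartheta_{j-1}=1$ within $5\cdot2^{j-2}$ of $\partial U$, and the earlier $\vartheta_i$ vanish beyond that distance. So $\chi_j\varphi=\1_\Omega(1-\vartheta_{j-1})\varphi$, which is $C$ times a bump. This proves \eqref{two}.

\textbf{Step 3}[The correction]

For each boundary cube $Q\in\cD_j$ with $j<J$, choose a cube $Q^*$ of side $2^j$, within $C2^j$ of $Q$, in the shell $\{x\notin\Omega:2^j\leq\dist(x,\partial U)\leq2^{j+1}\}$. Different levels use different shells, so the whole family has bounded overlap. Choose also one cube $Q_\infty$ of side $2^J$ in the shell of level $J$. Define
\[
b=-\sum_{j<J}\ \sum_{Q\in\cD_j\text{ light}}\pi_{Q^*}(\psi_Q\chi_j\nu)-\pi_{Q_\infty}(\chi_J\nu).
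\]
By \eqref{two} the double sum is bounded by $C(2^{-p}+C_p\epsilon_0)\rho$. We fix $p$ and then $\epsilon_0$ so that this is at most $\rho/20$. If $\epsilon_\delta\leq\epsilon_0$, no cube of level $J$ is rough. The last term is then bounded by $C_\delta\max_{Q\in\cD_J}\Delta_Q$, the maximum being over the cubes that meet $4U$. This is at most $\rho/20$ if $\epsilon_\delta$ is small.

\textbf{Step 4}[The decomposition]

Let $\mathsf T_j\sigma=\sum_{Q\in\cD_j}\pi_Q(\psi_Q\sigma)$. Telescoping,
\begin{align*}
\1_\Omega\nu+b={}&(1-\mathsf T_0)(\chi_0\nu)+(\mathsf T_J-\pi_{Q_\infty})(\chi_J\nu)\\
&+\sum_{j<J}\Big[\sum_{Q\in\cD_j\text{ light}}(\mathsf T_j-\pi_{Q^*})(\psi_Q\chi_j\nu)+(\mathsf T_j-\mathsf T_{j+1})(\chi_{j+1}\nu)\Big].
\end{align*}
The first term is the sum of the atoms $(1-\pi_Q)(\psi_Q\chi_0\nu)$, $Q\in\cD_0$, of total cost $\ls\D(\1_\Omega\nu)$. The second term is one atom of level $\lceil\log_2L\rceil$, of cost at most $C_\delta\lambda_J\mathsf E_J$. The bracket is the sum of the functions
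\[
(\pi_{Q'}-\pi_{Q^*})(\psi_{Q'}\psi_Q\chi_j\nu)\quad\text{and}\quad(\pi_Q-\pi_{Q''})\big(\psi_Q\psi_{Q''}(1-\vartheta_j)\chi_j\nu\big),
\]
where $Q,Q'\in\cD_j$, $Q''\in\cD_{j+1}$, and $Q$ is light in the first family. For each $Q$, boundedly many of them are nonzero. By \eqref{two} they are atoms of level $j$ and size $\ls t_Q$. We conclude with \eqref{tQ}.
\end{proof}

\section{Proof of Theorem \ref{thm:global}, upper bound}

Under $\oP_N(X)$ the mean number of points in $\square_R$ is at most $R^d/|\Sigma|$. So all these fields lie in one compact set. Their limit points are stationary, since translation is continuous in $L^1$. When $\oP^x$ has structure factor $S_x$, we write $\overline S=\int_\Sigma S_x\dd x$.

\begin{lemma}[Lower semi-continuity]\label{lem:lsc}
If $\oP_N(X)\to\oP$ along a sequence of $N$-point configurations, then $\liminf\F_N(X)/N\geq\oW(\oP)$.
\end{lemma}

\begin{proof}
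We may assume that $\F_N\ls N$, so that $\D(\nu)\ls N$ by \eqref{coercive}. By \eqref{D}, the measures $N^{-1}|\wh\nu|^2\dd k$ are uniformly translation bounded. Let $S_\infty$ be a vague limit along a subsequence that realizes the liminf. For $\varphi\in C_c^\infty$ and a compact $\Sigma'\subset\Sigma$,
\[
N^{-1}\int|\wh\varphi|^2|\wh\nu|^2\geq\int_{\Sigma'}|\la\mathsf t_{nx}\nu,\varphi\ra|^2\dd x .
\]
The function $(x,\cC)\mapsto|\la\cC-\mu(x),\varphi\ra|^2$ is continuous and nonnegative. Therefore $\int|\wh\varphi|^2\dd S_\infty\geq\int_\Sigma\E_{\oP^x}|\la\cC-\mu(x),\varphi\ra|^2\dd x$. This extends by density to Schwartz $\varphi$. Hence, with $\rho(x)$ the intensity of $\oP^x$,
\begin{equation}\label{Sinf}
S_\infty\geq\overline S+\delta_0\int_\Sigma(\rho-\mu)^2 .
\end{equation}
For small $\tau$, Lemma \ref{lem:symbol} and \eqref{F} give $\liminf\F_N/N\geq\int w_\tau\dd S_\infty-c_\tau-C\tau^\alpha$. Since $w_\tau(0)=\infty$, $\oP$ is admissible. Now let $\tau\to0$ and use \eqref{Wtau}.
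\end{proof}

\begin{lemma}[Volume]\label{lem:vol}
Let $\mathbf\Pi_n$ be a Poisson process whose intensity is $1$ on $n\Sigma$. For stationary $\oP$,
\[
\inf_{\cO\ni\oP}\limsup_{n\to\infty}n^{-d}\log\mathbf\Pi_n(\oP_N\in\cO)\leq-\oEnt[\oP],
\]
where $\cO$ runs over neighborhoods. For $\Sigma=\square_1$ the same holds for $\mathbf L_n$ and $\Ent$.
\end{lemma}

\begin{proof}
This is the standard argument of \cite{GZ,LS}. Take neighborhoods $\cO_n$ that shrink slowly to $\oP$, and let $\bQ$ be $\mathbf\Pi_n$ conditioned on $\oP_N\in\cO_n$. Let $\bQ^x$ be the law of $\mathsf t_{nx}\cC$ under $\bQ$. Use superadditivity over a grid of side $R$, and average over the shifts of the grid. For compact $\Sigma'\subset\Sigma$ and large $n$ this gives
\[
-\log\mathbf\Pi_n(\oP_N\in\cO_n)=\Ent[\bQ\,|\,\mathbf\Pi_n]\geq\frac{n^d}{R^d}\int_{\Sigma'}\Ent\big[\bQ^x|_{\square_R}\,\big|\,\mathbf\Pi|_{\square_R}\big]\dd x .
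\]
We have $|\Sigma|^{-1}\mathrm dx\otimes\bQ^x=\E_{\bQ}\oP_N\to\oP$, and relative entropy is lower semi-continuous. Let $n\to\infty$, $\Sigma'\uparrow\Sigma$ and $R\to\infty$. For $\mathbf L_n$, use also convexity in $x$.
\end{proof}

Let $\mathbf M_N=\exp(-\theta_N\F_N-N\beta\sum_i\zeta(x_i))\dd X_N$. By \eqref{split}, $\bP_{N,\beta}$ is its normalization. The upper bound that we need is
\begin{equation}\label{upper}
\inf_{\cO\ni\oP}\limsup_{N\to\infty}v_N^{-1}\log\mathbf M_N(\oP_N\in\cO)\leq-\cJ(\oP)\qquad\text{for every }\oP .
\end{equation}

\begin{proof}[Proof of \eqref{upper}]
For $\epsilon\in(0,1]$, let $\mathbf\Pi_n$ have intensity $1$ on $n\Sigma$ and $\epsilon e^{-t_0\zeta(\cdot/n)}$ elsewhere. If $\mathcal A$ is a set of $N$-point configurations with at most $N_{\rm out}$ points outside $n\Sigma$, then for large $N$
\begin{equation}\label{Poi}
\int_{\mathcal A}e^{-N\beta\sum\zeta(x_i)}\dd X_N\leq\epsilon^{-N_{\rm out}}\,\frac{N!}{N^N}\,e^{N(|\Sigma|+C\epsilon)}\,\mathbf\Pi_n(\mathcal A).
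\end{equation}
For $f\in C_c(\Sigma)$ and a probability density $\varphi\in C_c(\R^d)$,
\begin{equation}\label{emp}
|\Sigma|\int f(x)\la\cC,\varphi\ra\dd\oP_N=\frac1N\sum_if(x_i)+o(1).
\end{equation}
The left side is lower semi-continuous when $f\geq0$. So $N_{\rm out}/N$ is arbitrarily small on small neighborhoods of an admissible $\oP$. By Lemma \ref{lem:vol}, letting $\epsilon\to0$ last, the left side of \eqref{Poi} decays on such neighborhoods at rate at least $\oEnt[\oP]+1-|\Sigma|$. It is always at most $e^{CN}$. With Lemma \ref{lem:lsc}, this proves \eqref{upper} for $\theta>0$. For $\theta=0$ we have $\theta_N\F_N\geq-o(N)$, so \eqref{upper} holds for admissible $\oP$.

It remains to exclude the other $\oP$ when $\theta=0$. Let $\phi(t)=t\sqrt{\log(1+t)}$. A Poisson variable $Z$ of mean $z\leq1$ satisfies $\E e^{\phi(Z)}\leq1+Cz$. So, by \eqref{Poi} with $\epsilon=1$, outside a set of $\mathbf M_N$-measure $e^{(C-T)N}$ we have
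\[
\theta_N\F_N\leq TN,\qquad\sum_{Q\in\cD_0}\phi(X(Q))\leq TN .
\]
Let $\mathrm{emp}_N=N^{-1}\sum\delta_{x_i}$. The first bound and \eqref{coercive} give $N\beta\int_{|\xi|\leq n}\wh g\,|\wh{\mathrm{emp}_N}-\wh\mu|^2\ls T$. Hence $\mathrm{emp}_N\to\mu$ weakly. The second bound makes the integrand in \eqref{emp} uniformly integrable. So every limit of $\oP_N$ along such configurations is admissible. Since $T$ is arbitrary, \eqref{upper} follows.
\end{proof}

\section{Proof of Theorem \ref{thm:global}, lower bound}

Suppose that $\oW(\oP)<\infty$. By \eqref{Wtau}, $\int_{|k|\leq1}w\dd\overline S<\infty$. Testing with the function used for the second bound in \eqref{D}, we get $\int_\Sigma\E_{\oP^x}\cC(\square_1)^2\dd x<\infty$. So $\overline S$ is translation bounded. Multiplying $w$ by a factor that grows slowly enough, we find a weight $\lambda$ with $\lambda/w\to\infty$ at $0$ and $\int_{|k|\leq1}\lambda\dd\overline S<\infty$. By Lemma \ref{lem:disc},
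\begin{equation}\label{ej}
\sum_j\lambda_j\mathsf e_j<\infty,\qquad\mathsf e_j:=\int_\Sigma\E_{\oP^x}\Delta_{Q_j}(\cC-\mu(x))^2\dd x .
\end{equation}
In particular,
\begin{equation}\label{LLN}
\Delta_{Q_j}(\cC-\mu(x))\to0\ \text{ in $\oP^x$-probability as $j\to\infty$, for a.e.\ }x .
\end{equation}

\begin{proposition}\label{prop:fund}
Let $\oP$ be admissible and satisfy \eqref{LLN}. Let $\cO$ be a neighborhood of $\oP$, and let $\mathrm{err}>0$. There are $C_*<\infty$, a compact $\Sigma'\subset\Sigma$, and, for large $N$, a random $N$-point configuration $X$ in $\{m_N>0\}$, with law $\bQ_N$, such that:
\begin{itemize}
\item[1.] $\oP_N(X)\in\cO$ almost surely.
\item[2.] $h(\bQ_N)\leq N\min(C_*,\ \oEnt[\oP]-|\Sigma|+\mathrm{err})$.
\item[3.] $\E\,\F_N(X,m_N)\leq N\min(C_*,\ \oW(\oP)+\mathrm{err})$.
\item[4.] If $\alpha\leq d/2$, then $\E X-m_N$ is a sum of at most $N$ balanced measures. Each has total variation at most $C_*$ and is supported in a cube of side at most $C_*$ inside $n\Sigma'$.
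\end{itemize}
If $\alpha\leq d/2$, then $m_N$ may be any uniformly bounded sequence of nonnegative functions of mass $N$, supported in $\square_{Cn}$, with $m_N(n\,\cdot)\to\mu$ locally uniformly on $\Sigma$.
\end{proposition}

We prove this in Section \ref{sec:fund}, and first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:global}]
Since $\zeta=0$ on $\Sigma$, \eqref{Jensen} gives
\[
\log\mathbf M_N(\oP_N\in\cO)\geq\log(N!/N^N)-h(\bQ_N)-\theta_N\E\,\F_N .
\]
Hence $\liminf v_N^{-1}\log\mathbf M_N(\oP_N\in\cO)\geq-\cJ(\oP)$ whenever \eqref{LLN} holds. For $\theta>0$ this covers every $\oP$ with $\cJ(\oP)<\infty$.

For $\theta=0$, tile space with independent copies of $\oP^x|_{\square_R}$ and apply a uniform random shift. The resulting tagged process is admissible, and it satisfies \eqref{LLN} by the law of large numbers. By convexity its entropy is at most $\oEnt[\oP]$, and it tends to $\oP$ as $R\to\infty$. So the lower bound holds for every $\oP$ in this case too.

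Lemma \ref{lem:fill} below, with $f=m_N$, shows that the total mass of $\mathbf M_N$ is at least $e^{-Cv_N}$. By \eqref{coercive} it is at most $e^{Cv_N}$. The fields lie in a compact set, and the local upper and lower bounds match. Hence $\cJ$ is lower semi-continuous, $\min\cJ$ is finite, and the total mass is $\exp(-v_N\min\cJ+o(v_N))$. The LDP follows from \cite[Theorem 4.1.11]{DZ}, and the expansion from \eqref{split}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The quantity minimized equals $a(n)(\F_N/N+c_{N,0})$. By Lemma \ref{lem:lsc}, Proposition \ref{prop:fund} and Lemma \ref{lem:fill}, $\inf\F_N/N$ tends to $\min\oW$, which is finite and attained. Dilating a process of intensity $1$ to intensity $\rho$ multiplies $\int w\dd S$ by $\rho^{2-2\alpha/d}$. This gives the formula and shows that $C_{\alpha,d}$ is attained. It is positive, because $S=0$ would force $\cC$ to be the Lebesgue measure.
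\end{proof}

\section{Proof of Proposition \ref{prop:fund}}\label{sec:fund}

We first turn a continuous density into particles. The integer $r_0$ below is a large constant that depends only on $\mu$ and $A$.

\begin{lemma}[Discretization]\label{lem:fill}
Let $N$ be large, and let $0\leq f\leq2m_N$ have integer mass $N'\leq N$. If $\alpha>d/2$, assume also that $f=0$ on a family of cubes and that $f\geq m_N/2$ elsewhere. These cubes must be unions of cells of the grid $r_0\mathbb Z^d$, have disjoint closures, and lie in $n\Sigma$ at distance at least $\sqrt n$ from its boundary.

Then there is a random configuration $Y$ of $N'$ points in $\{f>0\}$, whose density with respect to $\Leb$ is at most $\exp(C\sqrt{NN'})$, such that
\[
\E\,\D(Y)\ls N',\qquad\E\int_{|k|\leq1}w_N|\wh Y-\wh f|^2\ls\sqrt{NN'} .
\]
If $\alpha\leq d/2$, the points are independent and $\E Y=f$. In both cases, $\E\,\F_N(Y,m_N)\ls N$ when $f=m_N$.
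\end{lemma}

\begin{proof}
For independent points whose densities add up to a bounded function, the density with respect to $\Leb$ is a permanent, hence at most $C^{N'}$. Also $\E\,\D(Y)\ls N'$. The last claim of the lemma follows from the others and from \eqref{D} and \eqref{F}.

\textbf{Step 1}[The case $\alpha\leq d/2$]

Enclose the support of $f$ in a cube whose side is a power of $2$ comparable to $n$, and subdivide it dyadically. Order its unit cubes so that each dyadic subcube is a consecutive run. Following this order, split $f$ into $N'$ probability densities $f_i$, sharing unit cubes proportionally when needed. Sample one point from each $f_i$, independently.

Let $\ell_i\geq1$ be the side of the smallest dyadic cube that carries $f_i$. At most two of the $f_i$ have mass both inside and outside a given dyadic cube. So $\#\{i:\ell_i>2^j\}\ls\min(N',N2^{-jd})\leq\sqrt{NN'}\,2^{-jd/2}$. We use Lemma \ref{lem:symbol}, and on $|k|\leq1/n$ the integrability of $|\xi|^2\wh g$. This gives
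\[
\E\int_{|k|\leq1}w_N|\wh Y-\wh f|^2\ls\sum_i\int_{|k|\leq1}w_N\min(1,\ell_i^2|k|^2)\ls\sum_i\ell_i^{1/4}\ls\sqrt{NN'} .
\]

\textbf{Step 2}[The case $\alpha>d/2$: cells of integer mass]

The region $\{f>0\}$ is connected, since $d\geq2$. By the interior cone condition, each of its points is within $Cr_0$ of a grid cube $Q_i$ contained in it. Assigning each point to the nearest $Q_i$ gives cells $\Omega_i\supset Q_i$ of diameter $\ls r_0$. Join two cells if they are at distance at most $1$. This graph is connected, and its degree is bounded independently of $r_0$.

For an edge $(i,i')$ of a spanning tree, the function $r_0^{-d}(\1_{Q_i}-\pi_{Q_{i'}}\1_{Q_i})$ is balanced, is $O(r_0^{-d})$, and moves one unit of mass between the two cells. Starting from the leaves, add multiples of these functions, with coefficients in $[0,1)$, to make the mass $n_i$ of each cell an integer. Call the result $f'$. For large $r_0$ we have $c\leq f'\leq C$ on the region, so $n_i\asymp r_0^d$. Sample $n_i$ independent points from $f'\1_{\Omega_i}/n_i$, and let $\nu_i$ be this configuration minus $f'\1_{\Omega_i}$.

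\textbf{Step 3}[Moments of one cell]

Let $\mathbf m_i\in\R^D$ list the integrals against $\nu_i$ of the monomials of degree $1$ to $A-1$, centered and scaled to $Q_i$. We claim that, for $r_0$ large and fixed, the law of $\mathbf m_i$ dominates $c$ times the Lebesgue measure on $[-1,1]^D$.

Each point can be generated by a coin which, with a fixed probability $p>0$, makes it uniform in $Q_i$. Condition on the coins and on the other points, and let $l$ be the number of uniform points. Then $\mathbf m_i=Z_l+\mathbf m'$, where $\mathbf m'$ is the conditional mean and $Z_l$ is a centered sum of $l$ independent copies of a fixed bounded, nondegenerate random vector. Since $\E|\mathbf m'|^2\leq\E|\mathbf m_i|^2\ls n_i$, with probability at least $1/2$ we have $l\geq pn_i/2$ and $|\mathbf m'|\ls\sqrt{n_i}$.

The characteristic function of one summand is $O(|t|^{-1/(A-1)})$, by van der Corput's estimate for polynomial phases \cite[Proposition 2.1]{SW}. So one of its powers is integrable. By the local limit theorem \cite[Theorem 19.1]{BR}, the density of $Z_l/\sqrt l$ converges uniformly to a Gaussian density. The claim follows.

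\textbf{Step 4}[Constraints at all scales]

Let $2^{j_N}\in[n,2n)$. For $Q\in\cD_j$ with $j\leq j_N$, let $\nu_Q$ be the sum of the $\nu_i$ such that $Q$ contains the center of $Q_i$. At level $j$ there are $\ls\min(N',N2^{-jd})$ cubes for which this sum is not empty. We condition on the event
\begin{equation}\label{constraint}
\|\pi_Q\nu_Q\|_\infty\leq2^{-j(A+d)}\quad\text{for all }Q\in\cD_j,\ j\leq j_N .
\end{equation}
Each $\pi_Q\nu_Q$ is a linear function of $\mathbf m=(\mathbf m_i)_i$, and is $O(1)$ when all the coordinates of $\mathbf m$ are in $[0,1]$. Partition this unit cube into classes on which each $\pi_Q\nu_Q$ varies by at most $2^{-j(A+d)}$. This can be done with
\[
\log\#\{\text{classes}\}\ls\sum_j(1+j)\min(N',N2^{-jd})\ls\sqrt{NN'} .
\]
Take the class of largest volume and subtract one of its elements from it. The resulting set satisfies \eqref{constraint} and has coordinates in $[-1,1]$. By Step 3 and independence, \eqref{constraint} has probability at least $\exp(-C\sqrt{NN'})$. This proves the density bound. The bound on $\D(Y)$ holds surely, since the $n_i$ are bounded.

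Let $Q^+$ be the parent of $Q$. Then
\[
Y-f=(f'-f)+\sum_{Q\in\cD_0}(1-\pi_Q)\nu_Q+\sum_{j<j_N}\sum_{Q\in\cD_j}(\pi_Q-\pi_{Q^+})\nu_Q+\sum_{Q\in\cD_{j_N}}\pi_Q\nu_Q .
\]
By Lemma \ref{lem:atoms}, the first two terms have $\|\cdot\|_N^2\ls N'$, and level $j$ of the third has $\|\cdot\|_N^2\ls2^{-jd}N'$. The last term has $\|\cdot\|_N^2\leq n^{2A}\|\cdot\|_2^2\ls1$. Hence $\|Y-f\|_N^2\ls N'$, and we conclude by \eqref{low}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fund}]
We use parameters $\delta,L,\eta$ such that $L$ and $\delta L/2$ are multiples of $r_0$ and $1/\eta$ is an integer. We write
\[
\Lim=\limsup_{\delta\to0}\ \limsup_{L\to\infty}\ \limsup_{\eta\to0}\ \limsup_{N\to\infty}.
\]
The symbol $C_*$ denotes constants that depend on $\delta,L,\eta$ but not on $N$.

\textbf{Step 1}[Generating the configurations]

Let $\Sigma'=\{x:\dist(x,\Sigma^c)\geq\delta\}$. The \emph{blocks} are the cubes $K$ of the grid $(1+\delta)L\mathbb Z^d$ that are contained in $n\Sigma'$. Let $U_K\subset K$ be the concentric cube of side $L$. Independently for each block, draw $x_K$ uniformly with $nx_K\in K$, and then $\cC_K$ with law $\oP^{x_K}$. Resample each point of $\cC_K$ uniformly in its cell of the grid $\eta\mathbb Z^d$, and call the result $\tilde\cC_K$. Put $\nu_K=\tilde\cC_K-m_N$. For the cubes $Q$ that appear in Proposition \ref{prop:screen},
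\begin{equation}\label{pert}
\Delta_Q(\nu_K)\leq\Delta_Q(\cC_K-\mu(x_K))+C\eta\,\cC_K(5Q)/|Q|+o(1)\qquad(N\to\infty).
\end{equation}

Call $K$ \emph{good} if $\nu_K$ satisfies \eqref{top} with $U=\Omega=U_K$ and $\rho=2\mu(x_K)$. In that case $\cC_K(U_K)\ls L^d$, and Proposition \ref{prop:screen} gives $b_K$ and a balanced measure $\sigma_K=\1_{U_K}\nu_K+b_K$ supported in $K$. Let $\mathcal U$ be the union of the $U_K$ over good blocks, and
\[
f=\1_{\mathcal U^c}\,m_N+\sum_{K\text{ good}}b_K .
\]
For large $N$ we have $m_N/2\leq f\leq2m_N$ outside $\mathcal U$. Since each $\sigma_K$ has mass zero, $N'=\int f=N-\sum_{\text{good}}\cC_K(U_K)$ is an integer. Conditionally on the blocks, draw $Y$ from Lemma \ref{lem:fill}. Set
\[
X=Y+\sum_{K\text{ good}}\1_{U_K}\tilde\cC_K,\qquad\sigma=\sum_{K\text{ good}}\sigma_K,\qquad\text{so that}\quad\nu:=X-m_N=\sigma+(Y-f).
\]
Condition \eqref{top} involves at most $C_\delta$ cubes. So \eqref{LLN}, \eqref{pert} and dominated convergence in $x$ give
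\begin{equation}\label{small}
\Lim N^{-1}\E\big[\,|n\Sigma\setminus\mathcal U|+m_N(\mathcal U^c)+N'\,\big]=0 .
\end{equation}

\textbf{Step 2}[Entropy]

Let $p_K$ be the probability that $K$ is good, and $\bQ_K$ the law of $\1_{U_K}\tilde\cC_K$ given this event. Condition on the set of good blocks. By convexity of $h$ and the density bound in Lemma \ref{lem:fill}, the law $\bQ$ of $X$ satisfies
\[
h(\bQ)\leq\sum_Kp_Kh(\bQ_K)+C\,\E\sqrt{NN'} .
\]
Resampling preserves $\mathbf\Pi$, so it does not increase relative entropy. By \eqref{cond},
\[
p_Kh(\bQ_K)\leq L^d\,\E\,\Ent[\oP^{x_K}]+\log2-p_KL^d .
\]
Therefore $\Lim h(\bQ)/N\leq\oEnt[\oP]-|\Sigma|$. Moreover a resampled configuration of $l$ points has density at most $l!\,\eta^{-dl}$. So $p_Kh(\bQ_K)\leq C_*$, and $h(\bQ)\leq C_*N$.

\textbf{Step 3}[Energy estimate]

Each $\sigma_K$ is an atom of level $0$, with constants depending on $L$. By Lemma \ref{lem:atoms},
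\begin{equation}\label{crude}
\|\sigma\|_N^2\leq C_*N .
\end{equation}
With \eqref{low}, \eqref{D}, Lemma \ref{lem:fill} and the bounded density of the resampled points, this gives $\E\,\F_N\leq C_*N$. Now assume that $\oW(\oP)<\infty$, and fix $\tau$ and $\epsilon\in(0,1)$. We estimate the terms of \eqref{F}.

\textbf{Substep 3.1}[Low frequencies]

The atoms of all the $\sigma_K$ form an atomic decomposition of $\sigma$, with constants independent of the parameters. We take expectations in \eqref{cost} and use \eqref{pert} and \eqref{ej}. The term $C_\delta\lambda_J\mathsf e_J$ vanishes as $L\to\infty$. So
\[
\Lim N^{-1}\E\int_{|k|\leq1}\lambda|\wh\sigma|^2\leq C(\oP)<\infty .
\]
By \eqref{low} and \eqref{crude}, $\int_{|k|\leq\epsilon'}w_N|\wh\sigma|^2\leq C_*(\epsilon'+1/n)N$. For $\epsilon'\leq|k|\leq\epsilon$ we have $w_N\leq2w$ when $N$ is large. Let $\epsilon'\to0$ right after $N\to\infty$, and use Lemma \ref{lem:fill} and \eqref{small} for $Y-f$. We get
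\[
\Lim N^{-1}\E\int_{|k|\leq\epsilon}w_{N,\tau}|\wh\nu|^2\leq C(\oP)\sup_{0<|k|\leq\epsilon}\frac{w}{\lambda},
\]
which tends to $0$ with $\epsilon$.

\textbf{Substep 3.2}[Other frequencies]

Resampling preserves the counts in unit cubes, so $\E\,\D(\nu)\leq C(\oP)N$. Let $\varphi\in C_c^\infty(\square_R)$, and consider $\int|\varphi*\nu(y)|^2\dd y$. If $y+\square_R\subset U_K$ for a good $K$, then $\varphi*\nu(y)=\varphi*\nu_K(y)$. In $\Lim N^{-1}\E$, these $y$ contribute at most $\int|\wh\varphi|^2\dd\overline S$. The other $y$ only see $Y$, the background outside $\mathcal U$, and the charge within $R$ of the $\partial U_K$. By \eqref{small} and stationarity they contribute $0$.

Approximating a truncation of $\sqrt{w_\tau}$, we choose $\varphi$ and $\psi$ with $\|\psi\|_*\leq\epsilon$ and $w_\tau\1_{|k|\geq\epsilon}-\psi\leq|\wh\varphi|^2\leq w_\tau+\psi$. By \eqref{D} and Lemma \ref{lem:symbol},
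\[
\Lim N^{-1}\E\int_{|k|\geq\epsilon}w_{N,\tau}|\wh\nu|^2\leq\int w_\tau\dd\overline S+C(\oP)\epsilon .
\]

\textbf{Substep 3.3}[Short range part]

This is only needed for $\alpha\leq d/2$. We drop the particle--background term, which is negative. The background--background term is $\ls N\int u_{N,\tau}$. So is the expectation for the pairs that contain a point of $Y$, since these points are conditionally independent with intensity $f$. Pairs in different blocks are at distance at least $\delta L$, and contribute $\ls NL^de^{-c\delta^2L^2}$.

For a pair $x,y$ in one block, the resampled difference $\tilde x-\tilde y$ has a bounded density. So $\E u_{N,\tau}(\tilde x-\tilde y)\to\E u_\tau(\tilde x-\tilde y)$ boundedly as $N\to\infty$. Near $0$, $u_\tau$ is comparable to $|z|^{2\alpha-d}$ or to $\log(1/|z|)$. Treating $|x-y|\geq4\sqrt d\,\eta$ and the opposite case separately, we get $\E u_\tau(\tilde x-\tilde y)\leq C_\tau(1+u_\tau(x-y))$. By dominated convergence as $\eta\to0$,
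\[
\Lim N^{-1}\E\iint^{\neq}u_{N,\tau}\dd\nu\dd\nu\leq\int_\Sigma\int u_\tau\dd\rho_2^x\dd x+C\tau^\alpha .
\]
We add the three estimates, let $\epsilon\to0$, use \eqref{Wtau}, and let $\tau\to0$. This gives $\Lim\E\,\F_N/N\leq\oW(\oP)$.

\textbf{Step 4}[Conclusion]

We may assume that $\cO$ is defined by finitely many functions $\Phi(x,\cC)=f_0(x)e^{-\la\cC,\varphi\ra}$, with $f_0\in C_c(\Sigma)$ and $0\leq\varphi\in C_c(\R^d)$. Whatever $Y$ is, $\int\Phi\dd\oP_N(X)$ differs from
\[
\frac1{N|\Sigma|}\sum_K\int_{U_K}\Phi(x_K,\mathsf t_y\tilde\cC_K)\dd y
\]
by at most $C_\Phi(1/L+|n\Sigma\setminus\mathcal U|/N)+o(1)$. This sum has independent terms and variance at most $C_*/N$, and its mean tends to $\int\Phi\dd\oP$ in the iterated limit. So there is an event, determined by the blocks and of probability tending to $1$ in that limit, on which $\oP_N(X)\in\cO$.

Let $\bQ_N$ be the law of $X$ given this event. The entropy bounds survive by \eqref{cond}. The energy bounds survive because $\F_N\geq-CN$. If $\alpha\leq d/2$, then $Y-f$ still has conditional mean zero. So $\E X-m_N=\sum_K\E[\1_{K\text{ good}}\,\sigma_K]$, which is item 4. It remains to fix $\delta$, $L$ and $\eta$. For $\alpha\leq d/2$ we have used only the properties of $m_N$ listed in the statement.
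\end{proof}

\section{Proof of Theorem \ref{thm:local}}

Here $2\alpha=d-s\leq d$. We take $a=\wh g$. Then $w_{N,\tau}=w_\tau$ and $u_{N,\tau}=u_\tau$, so $\F=\F_N$ does not depend on $N$. We move the origin to $nx_0$, and write $X=\cC_N$, $m$ for the background, $\nu=X-m$ and $\rho=\mu(x_0)$. Fix $c_1>0$ such that $\square_{10c_1n}$ lies in the translate of $n\Sigma$ and $|m-\rho|\leq\rho/10$ on it. Constants may now depend on $x_0$ and $\theta$, but not on $T$.

Let $g_\tau$ be the smooth kernel with symbol $w_\tau$, defined up to a constant. It satisfies
\begin{equation}\label{gtau}
|\nabla^lg_\tau(z)|\leq C_{l,\tau}(1+|z|)^{2\alpha-d-l}\qquad(l\geq1).
\end{equation}
If one of $\sigma,\sigma'$ has mass zero, we write $(\sigma,\sigma')_\tau=\iint g_\tau\dd\sigma\dd\sigma'=\int w_\tau\wh\sigma\,\overline{\wh{\sigma'}}$.

\textbf{Step 1}[The local energy]

Let $\varepsilon=\alpha/(4d)$, and take $A$ even with $\varepsilon A\geq3d$. To a large scale $R$ we associate
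\[
r=R^{1-2\varepsilon}\ll\ell=R^{1-\varepsilon}\ll R .
\]
Let $\kappa_0\in C_c^\infty$ be an even probability density with $\wh{\kappa_0}\geq0$. Define $\kappa\in C_c^\infty$ by $1-\wh\kappa=(1-\wh{\kappa_0})^{A/2}$, and put $\kappa_r=r^{-d}\kappa(\cdot/r)$. The operator $\mathsf H\sigma=\sigma-\kappa_r*\sigma$ produces balanced measures. Its symbol $p$ satisfies $0\leq p\leq1$ and $p(k)\asymp\min(1,r|k|)^A$. With $[k]=|k|+1/\ell$, let
\[
\varpi_R(k)=[k]^{-2\alpha}\min(1,r[k])^A(1+|k|)^{-d-1},\qquad|\!|\!|\sigma|\!|\!|_R^2=\int\varpi_R|\wh\sigma|^2 .
\]
Then $\varpi_R\asymp\varpi_{8R}$. Since $\ell^{2\alpha}(r/\ell)^A\leq1$, we also have
\begin{equation}\label{compare}
w_\tau p\leq C_\tau\varpi_R,\qquad\varpi_R\ls w_1p+(1+|k|)^{-d-1}.
\end{equation}
If $\ell^{|\gamma|}|\partial^\gamma\chi|\leq C_\gamma$ for all $\gamma$, then
\begin{equation}\label{mult}
|\!|\!|\chi\sigma|\!|\!|_R\ls|\!|\!|\sigma|\!|\!|_R .
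\end{equation}
Indeed, write $\chi=\sum_{z\in\mathbb Z^d}\chi_z$, where $\wh{\chi_z}$ is supported within $C/\ell$ of $z/\ell$ and $\|\chi_z\|_\infty$ decays faster than any power of $|z|$. Split $\wh\sigma$ over cubes of side $1/\ell$, and use $\varpi_R(k+k')\ls(1+\ell|k'|)^C\varpi_R(k)$.

Let $\phi_R=\phi(\cdot/R)$, where $\phi$ is smooth and $\1_{\square_{1/2}}\leq\phi\leq\1_{\square_1}$. The \emph{local energy} is $I_R=|\!|\!|\phi_R\nu|\!|\!|_R^2$. By \eqref{mult}, \eqref{D} and \eqref{coercive},
\begin{equation}\label{glob}
I_R\ls\int|k|^{-2\alpha}(1+|k|)^{-d-1}|\wh\nu|^2\ls\F(X,m)+CN .
\end{equation}
For $R\leq c_1n/8$, put $R_i=8^iR$ and define the event
\[
\cG_R=\{\F(X,m)\leq c_2TN\}\cap\{I_{R_i}\leq TR_i^d\text{ for all }i\geq1\text{ with }R_i\leq c_1n\}.
\]
We choose $c_2$ so small that, for large $T$, the first condition implies the one at the largest $R_i$, by \eqref{glob}. In Steps 2 to 4 we assume that $X\in\cG_R$ and $R\geq R_0(T)$. The symbol $o(\cdot)$ refers to $R\to\infty$ with $T$ and $\tau$ fixed, uniformly in $N$ and in $X\in\cG_R$.

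\textbf{Step 2}[Density at scale $r$]

Let $\psi$ be supported in a cube of side $Cr$ that meets $\square_{3R}$, with $r^{|\gamma|}|\partial^\gamma\psi|\leq1$ for $|\gamma|\leq d+1$. We claim that
\begin{equation}\label{dens}
|\la\nu,\psi\ra|\ls\sqrt T\,R^{-\alpha/2}r^d,\qquad\text{and}\qquad|\nu|(\square_t)\ls t^d\quad\text{for all }t\geq R .
\end{equation}
If such a $\psi$ is balanced, then $|\wh\psi|\ls r^d(r|k|)^A$, and therefore $\int|\wh\psi|^2/\varpi_R\ls r^{d-2\alpha}$. Let $r_i=R_i^{1-2\varepsilon}$, let $i_*$ be the last index, and write
\[
\psi=(\psi-\psi*\kappa_{r_1})+\sum_{1\leq i<i_*}\psi*(\kappa_{r_i}-\kappa_{r_{i+1}})+\psi*\kappa_{r_{i_*}} .
\]
The $i$-th summand is $C(r/r_i)^d$ times a balanced function of the above type at scale $R_i$, and it is supported where $\phi_{R_i}=1$. By Cauchy--Schwarz it contributes
\[
\ls r^d\sqrt T\,R_i^{d/2}r_i^{-d/2-\alpha}\leq r^d\sqrt T\,R_i^{-\alpha/2}.
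\]
The first term is treated like $i=1$. The last one is treated with \eqref{glob}, since $R_{i_*}\asymp n$. This proves the first bound. Applied at the scales $R_i$, together with $|\nu|\leq\nu+2m$, it gives the second bound for $t\leq cn$. For larger $t$, use $|\nu|(\R^d)=2N$.

\textbf{Step 3}[Replacing the particles in a cube by a density]

Consider the cubes $U_i=\square_{R+10i\ell}$, $1\leq i\leq R^{\varepsilon/2}$. Let $\chi_i$ be a cutoff at scale $\ell$, equal to $1$ within $\ell$ of $\partial U_i$ and to $0$ beyond $2\ell$. The supports are disjoint. Apply \eqref{mult} to $\sum\pm\chi_i$ and average over the signs. This gives $\sum_i|\!|\!|\chi_i\nu|\!|\!|_R^2\ls I_{8R}\ls TR^d$. So for some $i$, which we take minimal, $U=U_i$ and $\chi=\chi_i$ satisfy
\begin{equation}\label{layer}
|\!|\!|\chi\nu|\!|\!|_R^2\ls TR^{d-\varepsilon/2}.
\end{equation}
Put $\nu_{\rm in}=\1_U(1-\chi)\nu$ and $\nu_{\rm out}=\1_{U^c}(1-\chi)\nu$. Note that $\nu_{\rm in}=\nu$ on $\square_R$. Let
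\[
G_\tau=\int w_\tau p\,|\wh{\nu_{\rm in}}|^2\leq C_\tau TR^d .
\]
By \eqref{dens}, $\|\kappa_r*\nu_{\rm in}\|_2^2=o(R^d)$. Since $1\leq2p+2(1-p)^2$, it follows that
\begin{equation}\label{nozero}
\int_{|k|\leq t}|\wh{\nu_{\rm in}}|^2\ls t^{2\alpha}G_1+o(R^d)\qquad(0<t\leq1).
\end{equation}
With \eqref{D}, \eqref{compare} and \eqref{mult}, this gives
\begin{equation}\label{IG}
I_R+\D(\nu_{\rm in})\ls G_1+R^d\ls TR^d .
\end{equation}

Let $\nu_1=\mathsf H(\chi\nu)$. By \eqref{dens}, $\nu_1\geq-2\rho$, and $\Delta_Q(\nu_1)\ls\sqrt TR^{-\alpha/2}$ for cubes of side at least $r$. Let $\delta=\delta(R)\to0$ so slowly that $C_\delta\leq R^{\varepsilon/4}$, $\epsilon_\delta\geq R^{-\alpha/4}$ and $\delta R\geq\ell$. We apply Proposition \ref{prop:screen} to $\nu_1$, with $\Omega=U^c$ and with the weight
\[
\lambda(k)=|k|^{-2\alpha}\max(1,(r|k|)^{-A})\asymp w/p .
\]
We obtain $b$, supported in $U$ within $\delta R$ of $\partial U$, with $|b|\leq\rho/5$. The support of $\nu_1$ has volume $\ls R^{d-\varepsilon}$. So \eqref{layer} and \eqref{D} give $\int_{|k|\leq1}\lambda|\wh{\nu_1}|^2+\D(\nu_1)\ls TR^{d-\varepsilon/2}$. Define
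\[
e=\nu_1-(\1_{U^c}\nu_1+b)=\1_U\nu_1-b .
\]
This measure is balanced. By \eqref{cost}, Lemmas \ref{lem:atoms} and \ref{lem:disc}, and $\|b\|_2^2\ls\delta R^d$,
\begin{equation}\label{e}
\int_{|k|\leq1}\lambda|\wh e|^2+\D(e)=o(R^d),\qquad\text{hence}\qquad\int\frac{w_\tau}p|\wh e|^2=o(R^d).
\end{equation}

We remove the charge $\omega=\mathsf H\nu_{\rm in}+e$, which is supported in $U$. With $X_{\rm ext}=\1_{U^c}X$, what remains is
\[
\nu^\flat:=\nu-\omega=X_{\rm ext}+f-m,\qquad f=\1_U\big(m+\kappa_r*(\nu_{\rm in}+\chi\nu)+b\big).
\]
The convolution is uniformly $o(1)$, so $\rho/2\leq f\leq2\rho$ on $U$. Since $\omega$ has mass zero, $\int f=X(U)=:M$. Put $\F^\flat=\F(X_{\rm ext},m-f)$. None of $U$, $f$, $\F^\flat$ depends on $\tau$.

\textbf{Step 4}[The energy released]

We claim that, for each $\tau\in(0,1]$,
\begin{equation}\label{key}
\F(X,m)-\F^\flat\geq G_\tau-Mc_\tau-C\tau^\alpha R^d-o(R^d).
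\end{equation}
After dropping nonnegative terms, the difference of the short range parts in \eqref{F} is at least
\[
-\iint u_\tau\,\big(2X_{\rm ext}\otimes f+2m\otimes\1_UX+f\otimes f\big)\geq-C\tau^\alpha R^d-o(R^d),
\]
by \eqref{dens}. The difference of the long range parts is $2(\nu,\omega)_\tau-(\omega,\omega)_\tau$. Since $p^2\leq p$, \eqref{e} gives $(\omega,\omega)_\tau\leq G_\tau+o(R^d)$. Next,
\[
(\nu,\omega)_\tau=G_\tau+(\chi\nu,\mathsf H\nu_{\rm in})_\tau+(\phi_{8R}\nu,e)_\tau+(\nu_{\rm out},\mathsf H\nu_{\rm in})_\tau+((1-\phi_{8R})\nu,e)_\tau .
\]
It suffices to show that the last four terms are $o(R^d)$.
\begin{itemize}
\item For the first two, use Cauchy--Schwarz with \eqref{compare}, \eqref{layer}, \eqref{e} and $I_{8R}\ls TR^d$.
\item The supports of $\nu_{\rm in}$ and $\nu_{\rm out}$ are at distance at least $\ell$. By \eqref{gtau}, $|\mathsf Hg_\tau(z)|\leq C_\tau r^A|z|^{2\alpha-d-A}$ for $|z|\geq\ell$. By \eqref{dens}, the third term is at most $C_\tau R^{2d}(r/\ell)^A=o(1)$.
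\item Let $v=g_\tau*((1-\phi_{8R})\nu)$. By \eqref{gtau} and \eqref{dens}, $|\nabla^lv|\leq C_{l,\tau}R^{2\alpha-l}$ on $\square_{3R}$ for $l>d$. Subtract from $v$ its Taylor polynomial of degree $d$, and cut off between $\square_{2R}$ and $\square_{3R}$. The result $\tilde v$ obeys these bounds for all $l\geq0$, and the fourth term equals $\la e,\tilde v\ra$. We have $\int(r|k|)^A|\wh{\tilde v}|^2\leq C_\tau(r/R)^AR^{4\alpha+d}=o(1)$. By \eqref{e} and \eqref{D}, $\int(r|k|)^{-A}|\wh e|^2=o(R^d)$. Now use Cauchy--Schwarz.
\end{itemize}
This proves \eqref{key}.

For any configuration $Y$ of $M$ points in $U$ we also have the identity
\begin{equation}\label{glue}
\F(X_{\rm ext}+Y,m)=\F^\flat+\F(Y,f)+2\la Y-f,(g_1+u_1)*\nu^\flat\ra .
\end{equation}

\textbf{Step 5}[Bootstrap, and proof of item 1]

Fix one of the cubes $U_i$. Given the configuration $X_{\rm ext}$ outside it, the configuration $Y$ inside has density $e^{-\theta_N\F(X_{\rm ext}+Y,m)}/Z(X_{\rm ext})$ with respect to $\Leb$, on the configurations with $N-|X_{\rm ext}|$ points.

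Let $X\in\cG_R$ satisfy $U=U_i$ and $I_R>TR^d$. By \eqref{key} with $\tau=1$ and \eqref{IG}, $\F(X,m)\geq\F^\flat+(cT-C)R^d$. Apply Step 1 of Lemma \ref{lem:fill} to $f$, with $M$ in place of $N$. It gives a law for $Y$ with $\E Y=f$, $h\ls R^d$ and $\E\,\F(Y,f)\ls R^d$. The last term of \eqref{glue} has mean zero. By \eqref{Jensen}, $Z(X_{\rm ext})\geq\exp(-\theta_N\F^\flat-CR^d)$.

So the conditional density at every such $X$ is at most $e^{(C-cT)R^d}$. The total $\Leb$-measure of the configurations in $U_i$ is $e^{|U_i|}$. Summing over $i$, for large $T$,
\[
\bP_{N,\beta}(\cG_R\cap\{I_R>TR^d\})\leq e^{-cTR^d}.
\]
The total mass of $\mathbf M_N$ is at least $e^{-CN}$, so $\bP_{N,\beta}(\F>c_2TN)\leq e^{-cTN}$ for large $T$. Consider the largest scale $R_i$ at which the definition of $\cG_R$ fails, and sum over it. We get
\begin{equation}\label{good}
\bP_{N,\beta}(\cG_R^c)\leq e^{-cTR^d}\qquad(T\geq T_0,\ R_0(T)\leq R\leq c_1n/8).
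\end{equation}
Item 1 follows from \eqref{good} and the bound on $\D(\nu_{\rm in})$ in \eqref{IG}.

\textbf{Step 6}[Proof of item 2]

Let $R=R_N$ and $\mathbf L=\mathbf L_R(X)$. On $\cG_R$, \eqref{dens} confines $\mathbf L$ to a compact set $\mathcal K$ that does not depend on $T$. With \eqref{good} this gives exponential tightness. Since $R=o(n)$, we have $m\to\rho$ uniformly on $U$. So $M/R^d\to\rho$, and $f(R\,\cdot)\to\rho$ locally uniformly in the interior of $\square_1$. The points outside $U$ have a uniformly negligible effect on $\mathbf L$. Also $\inf\cJ_0$ is finite, by Theorem \ref{thm:global} applied to the uniform density on a cube of volume $1/\rho$.

Fix $T\geq T_0$, $\mathrm{err}>0$, a process $\bP'$ with $\cJ_0(\bP')<\infty$, and a neighborhood $\cO'$ of $\bP'$. We claim that for every $\bP$ and every $t<\cJ_0(\bP)$ there is a neighborhood $\cO$ of $\bP$ such that, for large $N$,
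\begin{equation}\label{swap}
\bP_{N,\beta}(\cG_R,\ \mathbf L\in\cO)\leq e^{-R^d(t-\cJ_0(\bP')-\mathrm{err})}\ \bP_{N,\beta}(\mathbf L\in\cO').
\end{equation}
We prove the next two estimates along arbitrary sequences $X\in\cG_R$, so they hold uniformly.

First, suppose that $\mathbf L\to\bP$. Then $\bP$ is stationary. By \eqref{IG}, the proof of \eqref{Sinf} applies to the vague limits $S_\infty$ of $R^{-d}|\wh{\nu_{\rm in}}|^2\dd k$. By \eqref{nozero}, $S_\infty(\{0\})=0$. So $\bP$ has intensity $\rho$, and its structure factor $S\leq S_\infty$ has no atom at $0$. Since $p\to1$ locally uniformly away from $0$, we get $\liminf G_\tau/R^d\geq\int w_\tau\dd S$. Letting $\tau\to0$ in \eqref{key},
\begin{equation}\label{first}
\liminf R^{-d}\big(\F(X,m)-\F^\flat\big)\geq\W(\bP).
\end{equation}
In particular, if $\bP$ is not stationary with intensity $\rho$, the left side of \eqref{swap} vanishes for small $\cO$ and large $N$.

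Second, apply Proposition \ref{prop:fund} with $M$ particles, background $f$, uniform density $\rho$ on the open cube of volume $1/\rho$, and $\oP^x=\bP'$. We obtain a law $\bQ$ for $Y$ such that $\mathbf L_R(X_{\rm ext}+Y)\in\cO'$ almost surely and
\[
h(\bQ)+\theta_N\E\,\F(Y,f)\leq R^d\big(\cJ_0(\bP')-1+\mathrm{err}/3\big).
\]
Within distance $cR$ of $M^{1/d}\Sigma'$, the charge $\nu^\flat$ is a function that is uniformly $o(1)$. By \eqref{gtau} and \eqref{dens}, both $\nabla^Ag_1*\nu^\flat$ and $u_1*\nu^\flat$ therefore tend to $0$ uniformly on $M^{1/d}\Sigma'$. By item 4 of Proposition \ref{prop:fund} and Taylor's formula, the last term of \eqref{glue} has mean $o(R^d)$. So \eqref{Jensen} gives
\begin{equation}\label{second}
Z(X_{\rm ext})\,\bP_{N,\beta}(\mathbf L\in\cO'\mid X_{\rm ext})\geq\exp\big(-\theta_N\F^\flat-R^d(\cJ_0(\bP')-1+\mathrm{err}/2)\big).
\end{equation}

Now write $t=\theta t_1+t_2$ with $t_1<\W(\bP)$ and $t_2<\Ent[\bP]$, and take $\cO$ small. Fix $i$ and condition on the exterior of $U_i$. By \eqref{first} and \eqref{second}, at every $X\in\cG_R$ with $U=U_i$ and $\mathbf L\in\cO$, the conditional density is at most
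\[
\exp\big(-R^d(\theta_Nt_1-\cJ_0(\bP')+1-\mathrm{err}/2)\big)\,\bP_{N,\beta}(\mathbf L\in\cO'\mid X_{\rm ext}).
\]
By Lemma \ref{lem:vol}, the interior configurations with $\mathbf L\in\cO$ have $\Leb$-measure at most $e^{R^d(1-t_2)}$. Integrating, and summing over the at most $R$ values of $i$, proves \eqref{swap}.

For the upper bound, take $\cO'=\mathcal P(\Conf)$ and $\bP'$ nearly minimizing in \eqref{swap}, and use \eqref{good} with $T$ large. For the lower bound, cover $\mathcal K$ by finitely many neighborhoods $\cO$ with $t=\inf\cJ_0-\mathrm{err}$, and sum \eqref{swap} over them. The left sides add up to at least $1/2$, so
\[
\liminf R^{-d}\log\bP_{N,\beta}(\mathbf L\in\cO')\geq-\big(\cJ_0(\bP')-\inf\cJ_0\big)-2\,\mathrm{err}.
\]
Matching local bounds and exponential tightness give the LDP, with a good rate function \cite[Theorem 4.1.11, Lemma 1.2.18]{DZ}.

\textbf{Step 7}[Proof of item 3]

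Take any sequence of windows $R^{(j)}\to\infty$. For fixed $R$, the map $\mathbf L_R$ is continuous. So we can choose $N_j$ in the convergent subsequence such that $R^{(j)}=o(N_j^{1/d})$, and such that the laws of $\mathbf L_{R^{(j)}}(\cC_{N_j})$ and $\mathbf L_{R^{(j)}}(\cC)$ are within $\exp(-j(R^{(j)})^d)$ in the Prokhorov distance. By Strassen's coupling the two sequences are exponentially equivalent. Item 2 and \cite[Theorem 4.2.13]{DZ} complete the proof. \qed

\end{document}
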